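# Tight Single-Exponential Complexity of Crossing Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Crossing Number problem asks whether an $n$-vertex graph can be drawn in the plane with at most $k$ crossings. Grohe proved in 2001 that it is fixed-parameter tractable, and conjectured that the dependence on $k$ can be made single-exponential. The best dependence known so far is $2^{O(k\log k)}$. Our first theorem gives a deterministic algorithm with running time $2^{O(k)}\cdot n^{O(1)}$.

For drawings on two or three layers, Fomin, Golovach, Inamdar, Saurabh and Zehavi recently obtained subexponential algorithms, so one may hope for the same in general. Our second theorem rules this out: Crossing Number has no $2^{o(k)}\cdot n^{O(1)}$-time algorithm unless FPT = W[1]. Under this assumption, the optimal dependence on the number of crossings is therefore $2^{\Theta(k)}$.

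## 1 Introduction

Minimizing crossings is a central problem of Graph Drawing. In its basic form, Crossing Number, we are given an $n$-vertex graph $G$ and an integer $k$, and must decide whether $G$ has a drawing with at most $k$ crossings. The problem is NP-complete [9].

Grohe [10] solved it in time $f(k)\cdot n^2$, with $f$ at least doubly exponential, and conjectured that time $2^{O(k)}\cdot n$ is possible. Kawarabayashi and Reed [15] outlined an algorithm that is linear in $n$. The best known running time is $2^{O(k\log k)}\cdot n$, due to Lokshtanov, Panolan, Saurabh, Sharma, Xue and Zehavi [18].

Restricted drawing styles can be much easier. Fomin, Golovach, Inamdar, Saurabh and Zehavi [7] solved the two-layer and three-layer versions with parameter dependence $2^{O(\sqrt k\log k)}$ and $2^{O(k^{2/3}\log k)}$, respectively. Their algorithms use small separators of the unknown drawing. Every drawing becomes a planar graph once its crossings are turned into vertices, so it is natural to ask whether unrestricted drawings behave in the same way.

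We determine the dependence on $k$ for the unrestricted problem. The first theorem attains the dependence that Grohe conjectured.

**Theorem 1.** *There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k$, runs in time $2^{O(k)}\cdot n^{O(1)}$ and either finds a crossing-minimal drawing of $G$ or correctly reports that more than $k$ crossings are needed.*

Our polynomial factor is not linear, and that part of the conjecture remains open. The second theorem shows that the exponent is optimal up to a constant factor.

**Theorem 2.** *Unless FPT = W[1], Crossing Number cannot be solved in time $2^{o(k)}\cdot n^{O(1)}$.*

As usual, $o(k)$ stands for $k/\alpha(k)$ with $\alpha$ computable, nondecreasing and unbounded. We are not aware of an earlier bound of this strength under any hypothesis. The theorem does not use the Exponential Time Hypothesis, which recent manuscripts claim to refute (see [17]).

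The main component of Theorem 1 is the following result.

**Theorem 3.** *Given also a tree decomposition of $G$ of width $t$, the task of Theorem 1 can be solved in time $2^{O(k+t)}\cdot n^{O(1)}$.*

| Source | Dependence on $k$ | Dependence on $n$ |
|---|---|---|
| Grohe [10] | at least doubly exponential | quadratic |
| Lokshtanov et al. [18] | $2^{O(k\log k)}$ | linear |
| Theorem 1 | $2^{O(k)}$ | polynomial |
| Theorem 2 | not $2^{o(k)}$, unless FPT = W[1] | any polynomial |

*Table 1: Results on Crossing Number.*

### 1.1 Our Methods

The algorithm follows Grohe's plan [10]: delete flat parts of the graph until the treewidth is small, and then work on a tree decomposition. We run the first phase by iterative compression, as is done for planarization in [13].

The second phase records partial facial walks, as in algorithms for the genus [14]. It describes them by a small plane graph, in the spirit of [5]. The new idea is to recover the names of the separator vertices from a tree of small degree. We find this tree by the method of Win [23] and of Fürer and Raghavachari [8].

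The lower bound reduces $q$-Clique on $N$ vertices to an instance with $f(q)\log N$ crossings. Reductions with such a parameter are used for other problems in [17, 20], and gadgets of exponential size give a similar barrier for Planar Steiner Tree [19]. We build on four known ideas:

- selecting one tile of a chain by a twist (Hliněný and Derňár [11]);
- overlaying two planar graphs with interleaved anchors (Cabello and Mohar [2]);
- holding vertices in place by an equilibrium of forces (Tutte [22a]);
- storing $\Theta(r^2)$ bits in an arrangement of $O(r)$ pseudolines (Knuth [16]).

The new ingredients are a gadget that compares two strings at constant cost per bit, and a way to make the selected tiles of different chains interact.

### 1.2 Other Related Work

Crossing Number has no polynomial kernel unless NP ⊆ coNP/poly [11]. Many of its variants are fixed-parameter tractable by the framework of Colin de Verdière and Hliněný [4]. Our Lemma 3 is a relative of Barnette's theorem [1] that 3-connected planar graphs have spanning trees of maximum degree three.

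## 2 Technical Overview

### 2.1 Overview of the Algorithm

At a separator of size $t$, the interface between the parts of a drawing is a plane graph with $O(k+t)$ edges. There are only $2^{O(k+t)}$ such graphs. The logarithm in the exponent comes from the $t!$ ways to name the separator vertices.

Suppose we know a tree of $G$ that spans the separator, and we include its drawing in the interface. A walk around the tree meets the separator vertices in an order that depends only on the rotation system of the tree. So it is enough to guess this rotation system. We show that a 3-connected graph with crossing number at most $k$ has a spanning tree with only $O(k/d^2)$ vertices of degree above $d$, for every $d\ge4$. This leaves $2^{O(k+t)}$ guesses.

### 2.2 Overview of the Lower Bound

We view Clique as the task of choosing one row from each of a few tables so that certain labels agree. A table becomes a chain of planar tiles, one tile per row. The chain is attached to a rigid frame with a twist, which forces one tile to open up and wrap around a part of the frame. All other tiles are drawn at no cost. Edge weights pin the vertices of the opened tile to prescribed faces of the frame.

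To compare two labels, one tile carries an arrangement of $O(r)$ curves, and the other carries the planar dual of such an arrangement. The two must be overlaid. This costs $\Theta(r^2)$ crossings, and the minimum is attained only if the arrangements are equal. Taking $r\approx\sqrt{\log N}$ gives the desired parameter.

## 3 Preliminaries and Problem Statement

**Graphs and drawings.** Graphs may have parallel edges. Edges have positive weights, which are integers outside Section 5. Drawings are on the sphere and satisfy the usual general-position conditions. A crossing costs the product of the weights of its two edges, and $\mathrm{cr}(G)$ is the minimum total cost of a drawing.

> **Crossing Number**
> *Input:* A graph $G$ and an integer $k\ge1$.
> *Task:* Decide whether $\mathrm{cr}(G)\le k$.

Replacing an edge of weight $w$ by $w$ unweighted paths of length two does not change $\mathrm{cr}$ (see [11]). Our algorithm handles weights, and our lower bound holds for simple unweighted graphs.

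The *planarization* of a drawing has a new vertex at every crossing. A *bridge* of a cycle $C$ is a chord of $C$, or a component of $G-V(C)$ together with its edges to $C$.

**Rotation systems.** Each edge has two *darts* $d$ and $\bar d$, one at each end. A *rotation system* orders the darts at each vertex cyclically, and $\rho(d)$ denotes the successor of $d$. Its faces are the orbits of $d\mapsto\rho(\bar d)$. For a connected graph, $|V|-|E|+\#\text{faces}\le2$, with equality exactly for the rotation systems of plane embeddings.

We use three standard facts.

**Proposition 1** ([21]; see [6, Chapter 7]). *Given a planar graph and an integer $r$, one can find in polynomial time a tree decomposition of width $O(r)$ or a subdivision of the $r\times r$ hexagonal grid.*

**Proposition 2** ([12, 22c]). *Every simple 2-connected graph $G$ has a polynomial-time computable tree decomposition of adhesion at most two in which each torso is a cycle or is 3-connected. Moreover, $G$ contains a subdivision of each torso in which every vertex of the torso represents itself.*

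**Proposition 3** (see [22b]). *The rotation systems of unlabelled plane graphs with at most $m$ edges and no isolated vertices can be listed in time $2^{O(m)}$.*

For the listing, walk around a spanning tree of each component, and record tree edges and other edges by two kinds of brackets.

## 4 Single-Exponential Algorithm

### 4.1 Step 1: Reducing the Treewidth

**Lemma 1.** *Let $G$ be connected, let $e\in E(G)$, and let $D_0$ be a drawing of $G-e$ of cost at most $k$. In polynomial time one can find either a tree decomposition of $G$ of width $O(k)$, or a cycle $C$ that is uncrossed in $D_0$ and a bridge $O$ of $C$ containing $e$, such that:*

1. *$C\cup O\ne G$;*
2. *the other bridges of $C$ can be drawn without crossings in a disc bounded by $C$;*
3. *if $\mathrm{cr}(G)\le k$, then $C$ is uncrossed in every optimal drawing of $G$.*

*Proof.* Apply Proposition 1 to the planarization of $D_0$, with $r$ a large multiple of $k$. If we get a tree decomposition, we remove the crossings from it and add the ends of $e$ and of all crossed edges to every bag.

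Otherwise we have a subdivided hexagonal grid. Away from its boundary, its hexagons bound closed discs with disjoint interiors, which we call *cells*. For a cell $x$, let $\Delta_j(x)$ be the union of the cells at distance at most $j$ from $x$. These are nested discs with disjoint boundaries. Put $s=3k+2$. The grid is large, so it has a row of $40k+1$ cells $x$ for which $\Delta_s(x)$ is defined and contains no end of $e$. Let $\mu(\Delta)$ be the total cost of the crossings of $D_0$ in $\Delta$.

We claim that some cell $x$ of this row satisfies
$$\mu(\Delta_j(x))\le j/10\qquad\text{for all }0\le j\le s.\tag{1}$$
If not, each $x$ has an index $j(x)$ with $\mu(\Delta_{j(x)}(x))\ge (j(x)+1)/10$. Repeatedly pick a remaining cell $x$ with the largest $j(x)$, and discard all cells of the row within distance $2j(x)+1$ of it. The picked discs are disjoint. Hence $40k+1\le\sum(4j(x)+3)\le40k$, a contradiction.

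Fix a cell satisfying (1) and write $\Delta_j=\Delta_j(x)$. Call $j\in\{1,\dots,s-1\}$ *clean* if the closed annulus between $\partial\Delta_j$ and $\partial\Delta_{j+1}$ contains no crossing. The index $1$ is clean. A crossing lies in at most two annuli. So for $2\le J\le s$, the number of clean indices below $J$ is at least
$$J-1-J/5\ \ge\ 0.3J.\tag{2}$$

For a clean $j$, start with the cycle $\partial\Delta_j$. Enlarge it as long as some path in the annulus avoids $\partial\Delta_{j+1}$, has two distinct ends on the current cycle, and otherwise runs outside it. Call the result $C_j$. The cycles $C_j$ are disjoint cycles of $G$, uncrossed in $D_0$.

Let $O_j$ be the bridge of $C_j$ that contains $\partial\Delta_{j+1}$. It contains nothing drawn inside $C_j$. Since $G$ is connected, it contains $e$ and everything drawn outside $\Delta_{j+1}$. Any other bridge outside $C_j$ lies in the annulus and has only one attachment, so it can be moved inside at no cost. Thus the bridges other than $O_j$ can be drawn in a disc bounded by $C_j$ at cost at most $j/10$.

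We return $C_1$ and $O_1$. Item 1 holds because $\partial\Delta_0$ lies inside $C_1$, and item 2 holds because costs are integers.

For item 3, suppose an optimal drawing $D$ of cost at most $k$ crosses $C_1$. There are at least $s-1-s/5>2k$ clean indices, so there is a least clean $J\ge2$ such that $C_J$ is uncrossed in $D$. By (2), at least $0.15J$ crossings of $D$ involve the cycles $C_j$ with $j<J$. The bridge $O_J$ lies on one side of $C_J$ in $D$. Redrawing all other bridges on the opposite side removes those crossings and adds cost at most $0.1J$. This contradicts optimality. ∎

### 4.2 Step 2: Trees of Small Degree

In this subsection, $H$ is a 3-connected unweighted graph with $\mathrm{cr}(H)\le k$.

**Lemma 2.** *For every nonempty $X\subseteq V(H)$ and real $\lambda\ge1$, the graph $H-X$ has at most $2\lambda|X|+k/\lambda$ components.*

*Proof.* Let there be $c\ge2$ components. Each has at least three neighbours in $X$. An edge *belongs* to a component if it has an end in it.

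Fix an optimal drawing, and keep each component independently with probability $1/\lambda$. For every crossing between edges of two different kept components, drop one of the two. In some outcome, $c'\ge c/\lambda-k/\lambda^2$ components survive.

Planarize the drawing of the edges of the survivors, and contract each survivor, together with its crossings, to one vertex. The result is planar and bipartite, and each survivor has three distinct neighbours in $X$. Hence $3c'\le2(c'+|X|)$, so $c'\le2|X|$. ∎

**Lemma 3.** *One can find in polynomial time a spanning tree $T$ of $H$ such that, for every integer $d\ge4$,*
$$\sum_{v}\max\{0,\deg_T(v)-d\}\le\frac{2k}{d-2}.\tag{3}$$

*Proof.* Start with any spanning tree and handle $d=|V(H)|,\dots,4$ in decreasing order. An *improvement* lowers the degree of a vertex of degree above $d$, and raises no degree to a value above $d$. Improvements preserve (3) for larger values of $d$, and there are at most $2|V(H)|$ of them for each $d$. We show how to find an improvement or establish (3).

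Initially let $X$ be the set of vertices of degree at least $d$. We shrink $X$, keeping all vertices of degree above $d$ in it, and maintain the following invariant.

> For every component $K$ of $T-X$ and every $a\in K$, we know a spanning tree of $H[K]$ which, substituted for $T[K]$, gives all vertices of $K$ degree at most $d$ and gives $a$ degree less than $d$.

Suppose an edge $ab$ of $H$ joins two components of $T-X$. Let $w\in X$ lie on the $a$–$b$ path of $T$. Make the substitutions for $a$ and $b$, add $ab$, and delete an edge at $w$ from the resulting cycle. This lowers the degree of $w$ and raises no degree above $d$.

If some such $w$ has degree above $d$, we have an improvement. Otherwise we leave $T$ unchanged and remove all these vertices $w$ from $X$. The modification just described takes place inside their new component, so it establishes the invariant for them. The old substitutions still work for all other vertices.

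If no improvement is found, we end with a set $X$ for which $H-X$ and $T-X$ have the same components. If $X$ is empty, (3) is trivial. Otherwise $T-X$ has at least $\sum_{v\in X}(\deg_T(v)-2)$ components. Lemma 2 with $\lambda=(d-2)/2$ bounds this sum by $(d-2)|X|+2k/(d-2)$, which is (3). ∎

**Corollary 1.** *A subtree of $T$ with $b$ leaves has $2^{O(k+b)}$ rotation systems.*

*Proof.* For $d\ge4$, let $n_d$ be the number of vertices of degree above $d$ in $T$. Applying (3) with $\max\{4,\lceil d/2\rceil\}$ gives $n_d=O(k/d^2)$. The subtree has fewer than $b$ vertices of degree at least three. So its number of rotation systems is
$$\prod_v(\deg(v)-1)!\ \le\ 6^b\prod_{d\ge4}d^{\,n_d}\ =\ 2^{O(k+b)}.\qquad∎$$

### 4.3 Step 3: The Dynamic Program

We are now given $G$, $k$ and a tree decomposition of width $t$.

**Preprocessing.** The crossing number is additive over blocks, so we assume that $G$ is 2-connected and nonplanar. A *planar piece* is a subgraph $A$ with at least two edges that shares exactly two vertices $u,v$ with the remaining edges, and for which $A+uv$ is planar. As in [3], we replace a planar piece by one edge $uv$ whose weight $w$ is that of a minimum $u$–$v$ cut of $A$.

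This preserves $\mathrm{cr}$. In one direction, $A$ contains $w$ paths from $u$ to $v$ that respect the edge weights as capacities, and the new edge can follow the least crossed of them. In the other, $A$ can be drawn in a thin strip along the new edge, with the two sides of a minimum cut close to $u$ and to $v$.

Planar pieces can be found by trying all pairs $u,v$, and the replacement does not increase the treewidth. So we assume that there are none. In particular, $G$ is simple.

**The decomposition.** Consider a rooted binary tree whose leaves are the edges of $G$. Let $F_\tau$ be the set of edges below a node $\tau$. At an inner node $\tau$ with children $\tau_1,\tau_2$, give colour 1 to $F_{\tau_1}$, colour 2 to $F_{\tau_2}$, and colour 3 to all other edges. Let $B_\tau$ be the set of vertices incident with at least two colours.

**Lemma 4.** *In polynomial time one can either conclude that $\mathrm{cr}(G)>k$, or find such a binary tree and a tree $T_\tau\subseteq G$ for each inner node $\tau$, such that:*

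1. *$|B_\tau|\le t+1$;*
2. *$T_\tau$ contains $B_\tau$, and all its leaves are in $B_\tau$;*
3. *$T_\tau$ has $2^{O(k+t)}$ rotation systems.*

*Proof.* Apply Proposition 2. Decompose each 3-connected torso with width at most $t$, which is possible because it is a minor of $G$. Decompose each cycle with width two. Glue these decompositions along the adhesion pairs, attach each edge of $G$ as a leaf to a bag containing it, and make the tree binary. Then each $B_\tau$ lies in one bag.

If $|B_\tau|\le3$, any minimal tree containing $B_\tau$ will do. Otherwise $B_\tau$ lies in a 3-connected torso $H$. Run the algorithm of Lemma 3 on $H$. If its output violates (3), then $\mathrm{cr}(G)\ge\mathrm{cr}(H)>k$. If not, take the minimal subtree containing $B_\tau$, let $T_\tau$ be its subdivision in $G$, and apply Corollary 1. ∎

**Layouts.** A *layout* of $F\subseteq E(G)$ is obtained from the graph formed by $F$ in two steps.

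1. Subdivide edges, and identify some disjoint pairs of subdivision vertices. A pair *costs* the product of the weights of its two edges. Unpaired subdivision vertices are *ports*, and they inherit the weight of their edge. A vertex is *open* if it is a port or is incident in $G$ with an edge outside $F$.
2. At each vertex that is not open, order the darts cyclically. At each open vertex, partition the darts into nonempty linearly ordered *runs*.

The successor $\rho(d)$ is now defined unless $d$ ends a run. The map $d\mapsto\rho(\bar d)$ splits the darts into cycles, called *closed faces*, and paths. The path that begins with the first dart of a run $I$ ends with the reverse of the last dart of some run, which we call $\pi(I)$.

The *score* of a layout is the number of closed faces minus the number of pairs. Its *state* consists of the set of runs, the permutation $\pi$, the vertex of each run, and the weights of the ports. Runs and ports are anonymous, while vertices of $G$ keep their names.

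States have a canonical form computable in polynomial time. Indeed, a port has at most two runs, so a connected part of a state can be traversed canonically once a starting run is chosen.

A layout of $E(G)$ without ports has score at most $2-|V(G)|+|E(G)|$, with equality exactly when its rotation system is planar. In that case each pair is a crossing or a removable touching. So the layout gives a drawing of $G$ of at most the same cost.

**Transitions.** A *transition* at an inner node $\tau$ consists of:

- a state for $F_{\tau_1}$ and a state for $F_{\tau_2}$;
- a matching between their ports, telling which ports to identify;
- a set of *links* $(I,J)$ between runs at a common vertex, each making the first dart of $J$ the successor of the last dart of $I$.

At a vertex that ceases to be open, the links must form one cycle through all its runs. At other vertices they must form disjoint paths.

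A transition combines any two layouts with the given states into a layout of $F_\tau$. The new state, the added cost and the added score depend only on the transition.

Every drawing $D$ in which no edge crosses itself induces a layout $L_\tau$ of each $F_\tau$. We subdivide the edges of $F_\tau$ at their crossings and pair up the crossings within $F_\tau$. The runs are the maximal intervals of darts of $F_\tau$ in the rotations of the planarization. The layout $L_\tau$ arises from $L_{\tau_1}$ and $L_{\tau_2}$ by a transition, the *transition of $D$ at $\tau$*.

The next lemma is the heart of the algorithm.

**Lemma 5.** *For each inner node $\tau$, one can compute in time $2^{O(k+t)}n^{O(1)}$ a list of transitions that contains the transition at $\tau$ of every such drawing of cost at most $k$.*

*Proof.* Fix a drawing $D$ and consider its planarization, with edges coloured as at $\tau$. A *corner* $(d,\rho(d))$ is *mixed* if its darts have different colours.

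In every face, join each mixed corner to the next mixed corner of the facial walk by a directed arc that runs inside the face, close to the walk. Give the arc the colour of the edges it follows. The arcs form a plane graph $\Gamma$, whose vertices are $B_\tau$ and some of the crossings.

At a vertex of $\Gamma$, each maximal one-coloured interval $I$ of darts lies between an outgoing and an incoming arc that are consecutive in $\Gamma$. The outgoing arc leads to $\pi(I)$. The matched ports are the crossings of colours 1 and 2, and the links join consecutive intervals of these two colours. So the transition of $D$ is determined by the rotation system of $\Gamma$, the directions and colours of its arcs, the weights at the crossings, and the names of the vertices in $B_\tau$.

*The graph $\Gamma$ has $O(k+t)$ arcs.* A corner contains at most two arc ends, so at most $8k$ arcs have an end at a crossing. Consider the other arcs. None is a loop. A loop would join two different corners of a vertex $u$, so it would have edges of $G$ on both sides, and $u$ would be a cut vertex.

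Let $Y$ consist of $B_\tau$ and all crossings. Then $3\le|Y|\le k+t+1$. Call two arcs *parallel* if they have the same ends and bound an open disc without points of $Y$. By Euler's formula, there are at most $3|Y|$ classes of parallel arcs.

A class with several arcs and ends $u,v$ lies in the closure of one such disc. The part of $G$ in this disc is uncrossed and meets the rest of $G$ only in $u$ and $v$. Since there are no planar pieces, this part has at most one edge. The class therefore uses at most two corners at $u$, and has at most four arcs. This proves the bound.

*Recovering the names.* Let $\Gamma^+$ be the union of $\Gamma$ and the drawing of $T_\tau$. Its vertices are $B_\tau$, the branching vertices of $T_\tau$, and the crossings that lie on the union. Arcs run inside faces, so $\Gamma^+$ is a plane graph, and it has $O(k+t)$ edges. Its *record* consists of:

- its unlabelled rotation system;
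- which edges are arcs, with their directions and colours;
- which vertices are crossings and which are in $B_\tau$;
- the weights of the edges at the crossings, which sum to at most $2k$;
- the position of one fixed leaf of $T_\tau$.

By Proposition 3, all possible records can be listed in time $2^{O(k+t)}$.

Start at the fixed leaf and walk around $T_\tau$. At a vertex of $G$, turn to the next tree dart, and at a crossing, go straight. The record suffices to perform this walk, which visits all of $B_\tau$. The sequence of *names* met by the walk depends only on the rotation system that $D$ induces on $T_\tau$.

Thus the record and this rotation system determine the transition. We try all $2^{O(k+t)}$ pairs and keep those that yield a valid transition. ∎

### 4.4 Proof of Theorems 1 and 3

*Proof of Theorem 3.* Preprocess $G$ and apply Lemma 4. At each node $\tau$ we keep at most one layout of $F_\tau$ for each state and each cost up to $k$.

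At a leaf, we keep the layouts with $0,\dots,k$ ports and no pairs in which every dart is a run. At an inner node, we apply every transition from Lemma 5 to the stored layouts of the children with the required states. For each state and cost, we keep a result of maximum score. This takes time $2^{O(k+t)}n^{O(1)}$.

At the root, we return the drawing given by a cheapest portless layout of score $2-|V(G)|+|E(G)|$. If there is none, we reject.

Suppose $D$ is an optimal drawing of cost at most $k$. By induction and Lemma 5, each node $\tau$ stores a layout with the state and cost of $L_\tau$ and at least its score. At the root, the score of $L_\tau$ is the largest possible. So an optimal drawing is found. ∎

*Proof of Theorem 1.* We may assume that $G$ is connected. Order its edges so that every prefix forms a connected graph. We compute optimal drawings of the prefixes one after another, and reject as soon as one needs cost above $k$.

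Let $G'$ be the current prefix, let $e$ be its last edge, and let $D_0$ be the known drawing of $G'-e$. Apply Lemma 1. If it returns $C$ and $O$, replace $G'$ by $C\cup O$ and give the edges of $C$ weight $k+1$.

By item 3, this does not increase the optimum if the optimum is at most $k$. Conversely, in a drawing of the new graph of cost at most $k$, the cycle $C$ is uncrossed and $O$ lies on one side of it. By item 2, the deleted bridges fit on the other side at no cost.

The restriction of $D_0$ still has cost at most $k$, so we can repeat. The graph shrinks each time, and eventually we obtain a tree decomposition of width $O(k)$. We then apply Theorem 3 and restore the deleted bridges. ∎

## 5 Lower Bound

We prove the following statement, from which Theorem 2 will follow.

**Lemma 6.** *There is a computable function $f$ with the following property. Given a graph $G_0$ on $N\ge2$ vertices and an integer $q$, one can construct in time $f(q)N^{O(1)}$ a simple unweighted graph $G$ and an integer $k\le f(q)\log N$ such that $\mathrm{cr}(G)\le k$ if and only if $G_0$ has a clique of size $q$.*

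Assume that $q\ge2$ and that $G_0$ has an edge. For each index in $[q]$, form a *vertex table* whose rows are the vertices of $G_0$. For each pair of indices, form an *edge table* whose rows assign two adjacent vertices to these indices. A *test* consists of the vertex table of an index and an edge table involving that index. A clique of size $q$ is a choice of one row per table such that, in every test, both rows give the index the same vertex.

During the construction we allow rational weights, *uncrossable* edges, and *rigid* vertices. At a rigid vertex, the cyclic order of the edges is prescribed up to reversal. We remove these features in Section 5.3.

### 5.1 Basic Gadgets

#### Patches

Put $r=\lceil\sqrt{\log_2N}\rceil+2$ and $R=1000r$. A *pattern* is a matrix $\beta\in\{0,1\}^{r\times r}$ with $\beta_{ij}=0$ when $\min\{i,j\}=1$ and $\beta_{ij}=1$ when $\min\{i,j\}=2$. There are at least $N$ patterns. Assign distinct patterns to the vertices of $G_0$.

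Extend $\beta$ by zeros to $\mathbb Z^2$, and then bilinearly to each unit square. Define
$$g_\beta(x,y)=3(x-y)+\beta(x,y).$$
This function increases in $x$ and decreases in $y$, at rates between 2 and 4. We use three families of curves, called *strands*:

1. the lines $y=j$ for $j\in[r]$;
2. the level curves $g_\beta=l$ for $l\in\mathbb Z+\frac12$ with $|l|<3r$;
3. the lines $x=i$ for $i\in[r]$.

There are $8r$ strands. The level curves are increasing, with $dy/dx\in[\frac12,2]$. Strands of one family are disjoint, strands of different families meet exactly once, and no three meet in a point. The coordinates of the intersection points lie in $\frac1{24}\mathbb Z\cap[-3r,3r]$.

Direct the strands rightwards or upwards. Outside a large disc, join the beginnings of the strands of family $d$ in a *hub* $s_d$, and their ends in a hub $s'_d$. This gives a plane graph $Q_\beta$ in a disc, with $s_1,s_2,s_3,s'_1,s'_2,s'_3$ in counterclockwise order on the boundary. Edges at hubs are *spokes*.

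Let $f_1=96x$, $f_2=72(x+y)$ and $f_3=96y$. At intersection points these are integers of absolute value at most $R/2$. On a strand of family $d$ we define *lengths* as follows:

- the first spoke, ending at a point $P$, has length $3R+f_d(P)$;
- the last spoke, starting at a point $P$, has length $3R-f_d(P)$;
- any other edge has length equal to the increase of $f_d$ along it.

Every strand has length $6R$, and every spoke has length at least $2.5R$. Along a non-spoke edge outside family $d$, the function $f_d$ changes by strictly less than the length. This follows from $72<96<\frac32\cdot72$.

Let $Q^+_\beta$ be $Q_\beta$ together with the boundary circle, subdivided once between $s_3$ and $s'_1$ and once between $s'_3$ and $s_1$. Give each of the eight boundary edges length $2R$.

- The **primal patch** of $\beta$ is $Q_\beta$ with unit weights. Its *anchors* are the six hubs.
- The **dual patch** of $\beta$ is the planar dual of $Q_\beta^+$, with lengths as weights, in which the outer vertex is split into eight *anchors* of degree one. The edges at the anchors are *legs*. Their inner ends are the six *knees*; two knees have two legs each.

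In the overlay of the two patches, the fourteen anchors have the counterclockwise *standard order*
$$*,\,s_1,\,*,\,s_2,\,*,\,s_3,\,*,\quad *,\,s'_1,\,*,\,s'_2,\,*,\,s'_3,\,*,$$
where $*$ denotes an anchor of the dual patch. We call the first seven anchors *left* and the others *right*.

**Lemma 7.** *The dual patch has the following properties.*

1. *The hubs $s_d,s'_d$ split its anchors into two groups of four. The minimum cuts between these groups have weight $6R$, and they are exactly the duals of the strands of family $d$.*
2. *After deleting the legs, every cut between two knees has weight at least $5R$.*

*Proof.* By planar duality, item 1 concerns shortest $s_d$–$s_d'$ paths in $Q_\beta^+$. A path without spokes has length $8R$. A path with two spokes and a boundary edge, or with at least four spokes, has length at least $7R$. On any other path, comparing lengths with the changes of $f_d$ gives length at least $6R$. Equality holds only if the path follows a strand of family $d$.

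A cut in item 2 contains the dual of a path of $Q_\beta$ between two hubs, and hence the duals of two spokes. ∎

**Lemma 8.** *Consider drawings of the primal patch of $\beta$ and the dual patch of $\gamma$ in a disc, with the anchors on the boundary in the standard order. There is such a drawing of cost at most $48rR$ if and only if $\beta=\gamma$.*

*Proof.* If $\beta=\gamma$, the overlay of $Q_\beta$ with its dual costs the total length of the strands, which is $8r\cdot6R$.

Conversely, each of the $8r$ drawn strands crosses a cut as in Lemma 7(1). So in a drawing of cost at most $48rR$, each strand $S$ crosses exactly the edges dual to a strand $S'$ of $Q_\gamma$ in the same family, once each. There are no other crossings. Hence $S$ is a simple arc, and it splits the vertices of the dual patch in the same way as $S'$ splits the faces of $Q_\gamma$.

Three strands, one from each family, cut the disc into six regions at the boundary and one triangle. Describe each region by its side of each of the three strands. The boundary regions always get the same six sign vectors. The triangle gets one of the other two, according to the order in which the strand of family 3 meets the other strands. For the strands $x=i$, $y=j$ and $g_\beta=l$, this order tells whether $g_\beta(i,j)<l$.

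Let $i',j',l'$ describe the corresponding strands of $Q_\gamma$. Their triangle contains a face of $Q_\gamma$, that is, a vertex of the dual patch. Because of its sign vector, this vertex must be drawn in the triangle of $i,j,l$. So the two triangles have the same sign vector, and
$$g_\beta(i,j)<l\iff g_\gamma(i',j')<l'.$$

Any two different values of $g_\beta$ on $[r]^2$ are separated by a level $l$. Therefore
$$g_\beta(i_1,j_1)<g_\beta(i_2,j_2)\ \Longrightarrow\ g_\gamma(i_1',j_1')<g_\gamma(i_2',j_2').\tag{4}$$
It follows that the maps $i\mapsto i'$ and $j\mapsto j'$ from $[r]$ to $[r]$ are strictly increasing. Both are thus the identity.

Finally, let $\min\{i,j\}\ge3$. The diagonal through $(i,j)$ contains a position where all patterns are 0 and a position where all patterns are 1. If $\beta_{ij}=1$, compare $(i,j)$ with the first position using (4). If $\beta_{ij}=0$, compare it with the second. In both cases $\gamma_{ij}=\beta_{ij}$. ∎

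#### The frame

Number the tables $i=0,1,\dots$. The *figure* of table 0 consists of the *corners* $a_0=(-1,4)$ and $b_0=(1,4)$, the *foot* $u_0=(0,-16)$, and the arc of the parabola $y=8x^2-4$ between the corners. The figure of table $i$, with points $a_i,b_i,u_i$, is obtained by scaling with $5^i$. Each figure lies strictly inside the triangle spanned by the corners and the lowest point of the next parabola.

Give the tests disjoint horizontal slabs within $0<y<1$. In the slab of each test, choose a rational point on the $y$-axis, its *arena*. Draw fourteen segments, the *lanes*, from the arena to rational points of the slab, one for each anchor and in the standard order.

The lanes of left anchors go left, and the others go right. The six lanes for the primal patch end on the parabola of the test's vertex table. The other eight end on the parabola of its edge table. We choose all lanes nearly horizontal, with $|dy|\le|dx|/2$.

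Each table $i$ has three kinds of segments, called its *tracks*:

- the edges of its *rim*, the convex polygonal path from $a_i$ to $b_i$ through the lane ends on its parabola and the lowest point of the parabola;
- the *hangers*, which join $u_i$ to the inner vertices of the rim;
- the two *sides* $u_ia_i$ and $u_ib_i$.

The *slope* of a track is $\sigma=dx/dy$, and always $|\sigma|\le\frac12$. The foot lies strictly below every tangent of the arc. Hence tracks do not cross, and each inner rim vertex lies strictly inside the triangle of its three neighbours.

Put a *node* at every end and intersection of tracks and lanes, and at the midpoint of every side. For each $i$, merge $a_i$ and $b_i$ into one node $v_i$ by contracting the segment between them. The result is a simple plane graph that depends only on $q$.

Let $W$ be a sufficiently large integer, depending only on $q$, and put $\Phi=W^2$. From now on, the constants in $O(\cdot)$ and $\Omega(\cdot)$ are computable from $q$, and do not depend on $W$, $r$ or $N$.

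An edge with displacement $(dx,dy)$ before the merging gets *length*
$$|dy|(\Phi+\sigma^2)\ \text{ on a track of slope }\sigma,\qquad\qquad \Phi|dx|\ \text{ on a lane.}$$
All these lengths are $\Theta(\Phi)$. Add edges of infinite length to obtain a triangulation $M$.

The **frame** is the planar dual of $M$, with lengths as weights, where infinite weight means uncrossable. It is 3-connected. We call its edges *gates* and its faces *rooms*, and we identify rooms with nodes. A curve drawn over the frame has a *route*, which is a walk in $M$. The length of the route is the total weight of the gates crossed.

Define
$$\varphi_\sigma(x,y)=2\sigma x+(\Phi-\sigma^2)y.$$
We place nodes in the plane in two ways. The *flat position* of a node at height $y$ is $(0,y)$. Its *$i$-position* is its true position if it lies on a track of table $i$, and its flat position otherwise. For $v_i$, each incident edge uses the corner at which it ends.

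**Lemma 9.** *Let $\sigma$ be the slope of a track.*

1. *With flat positions or with $i$-positions, traversing an edge raises $\varphi_\sigma$ by at most its length. With $i$-positions, the shortfall is $\Omega(1)$ on all lane edges and all edges of table $i$, except for edges of slope $\sigma$ traversed upwards, where it is zero.*
2. *The two sides are shortest walks from $u_i$ to $v_i$. Every other such walk is longer by $\Omega(1)$.*
3. *Between the ends of a left lane and a right lane of one test, the walk along these lanes is shortest. Every other walk is longer by $\Omega(\Phi)$.*

*Proof.* An upward step along a track of slope $\sigma'$ raises $\varphi_\sigma$ by $dy\,(\Phi+\sigma'^2-(\sigma-\sigma')^2)$ in true positions, and by $dy\,(\Phi-\sigma^2)$ in flat positions. Downward steps lower it. A lane edge changes it by at most $\Phi|dy|+O(1)$, which is at most half its length plus $O(1)$. This proves item 1.

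For item 2, the two sides have equal length. Apply item 1 to the walk up to its first visit to $v_i$, with $\sigma$ the slope of the side ending at the corner where the walk arrives.

For item 3, use the potential $\Phi x$, with $x=0$ at every $v_i$. A rightward step on a lane raises it by exactly the length. A track edge changes it by at most half the length. This includes the edges at $v_i$, which rise by at least $3\cdot5^i$ and move sideways by at most $5^i$. ∎

Finally, we give every rim edge and hanger $e$ a positive rational number $\omega_e=\Theta(1)$ such that at each inner rim vertex $z$,
$$\sum_{e\text{ with lower end }z}\omega_e\varphi_{\sigma_e}=\sum_{e\text{ with upper end }z}\omega_e\varphi_{\sigma_e}.\tag{5}$$
This asks for a positive linear dependence among three vectors $\pm(\sigma_e,\,1-\sigma_e^2/\Phi)$. As $\Phi$ grows, they tend to vectors pointing from $z$ to its neighbours. Since $z$ is inside the triangle of its neighbours, such a dependence exists and has bounded ratios. We scale these dependences one after another along the rim so that they agree on common edges.

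### 5.2 Main Step

**The chains.** Put $\eta=W^{-5}/r$. For a table $i$ with $\ell$ rows, take rigid vertices $h_0,\dots,h_\ell$. Row $j$ is represented by a *tile* with the following parts:

- vertices $a^j,b^j$, *heavy* edges $h_{j-1}a^j$ and $h_{j-1}b^j$ of weight $W$, and uncrossable edges $a^jh_j$ and $b^jh_j$;
- the *fan*, a copy of the rim and hangers with $a^j,b^j,h_{j-1}$ in place of $a_i,b_i,u_i$, in which an edge $e$ has weight $W^{-2}\omega_e$;
- for each test of the table, a patch for the pattern of the vertex that row $j$ gives to the tested index.

The patches are primal in vertex tables and dual in edge tables. Their weights are multiplied by $\eta$, and their anchors are identified with the corresponding rim vertices.

Each tile has a crossing-free *upright* drawing. Put $h_{j-1}$ at the foot, follow the tracks and lanes, draw each patch at its arena, and put $h_j$ above the corners. For $0<j<\ell$, the prescribed order at $h_j$ is the one obtained by stacking upright tiles. Clockwise, it reads:
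$$\text{the edges of tile }j+1\text{ from left to right},\quad h_jb^j,\quad h_ja^j.$$
In a drawing, we call $h_j$ *upright* if it has this order and *mirrored* if it has the reverse.

The vertices $h_0$ and $h_\ell$ are vertices of the frame. Their prescribed orders extend the embedding of the frame as follows.

- The vertex $h_0$ lies on the room $u_i$, outside the cycle formed by the two sides. The edges of tile 1 enter this room, clockwise from left to right. So $h_0$ counts as upright.
- The vertex $h_\ell$ lies on the room $v_i$, inside the rim. The two edges of tile $\ell$ enter this room, and the clockwise order is: the three gates, $h_\ell a^\ell$, $h_\ell b^\ell$. So $h_\ell$ counts as mirrored.

Let $G^\circ$ be the union of the frame and all chains.

**The budget.** The *toll* of a lane is its length, plus the weight of a heavy edge or of the corresponding fan edge for each track crossing its interior. The toll exceeds the length by $O(W)$. The *load* of a lane is $2R$ if it belongs to a leg, and otherwise the number of strands at its hub. The budget is $\kappa=\kappa_1+\kappa_2+\kappa_3+\kappa_4$, where

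| Term | Value | Size |
|---|---|---|
| $\kappa_1$ | $W\cdot$ (total length of all sides) | $O(W^3)$ |
| $\kappa_2$ | $W^{-2}\sum_e\omega_e\cdot\mathrm{length}(e)$, over all rim edges and hangers | $O(1)$ |
| $\kappa_3$ | $\eta\sum\mathrm{load}\cdot\mathrm{toll}$, over all lanes | $O(W^{-3})$ |
| $\kappa_4$ | $48rR\,\eta^2\cdot$ (number of tests) | $O(W^{-10})$ |

**Lemma 10.** *$G^\circ$ has a drawing of cost at most $\kappa$ if and only if $G_0$ has a clique of size $q$.*

*Proof.* Suppose there is a clique, and let it select row $j$ of table $i$. Draw the frame without crossings. Stack tiles $1,\dots,j-1$ upright in the room $u_i$, starting at $h_0$. Stack tiles $\ell,\dots,j+1$ upside down in the room $v_i$, starting at $h_\ell$.

Draw the heavy edges and the fan of tile $j$ along their tracks. In the room $v_i$, place $a^j$ to the left of the stack and $b^j$ to its right, and join them to $h_j$. Lead the spokes and legs along their lanes, and overlay the two patches of each test in its arena as in Lemma 8. The total cost is $\kappa$.

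For the converse, fix a drawing of cost at most $\kappa$. A crossing of two gates costs $\Omega(W^4)$, so there is none. The frame is 3-connected, so after a reflection it has its intended embedding. We now locate the heavy edges, the fans and the patches, in this order. We regard $h_0$ and $h_\ell$ as lying in $u_i$ and $v_i$, respectively.

**Claim 1.** *Crossings of heavy edges with gates cost $\kappa_1$, and heavy edges do not cross each other. Each table $i$ has a tile $j$, called selected, such that $h_{j-1}a^j$ follows the left side and $h_{j-1}b^j$ follows the right side. The hangers of this tile start inside the cycle $C=h_{j-1}a^jh_jb^j$.*

*Proof of the claim.* The paths $h_0a^1h_1\cdots a^\ell h_\ell$ and $h_0b^1h_1\cdots b^\ell h_\ell$ both lead from $u_i$ to $v_i$. Over all tables, these paths pay at least $\kappa_1$ for crossing gates, which leaves $O(1)$. By Lemma 9(2), each path follows a side. Also, no two heavy edges cross.

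Let $j$ be the least index such that $h_j$ is mirrored, and traverse the simple closed curve $C$ in the order written. Since $h_{j-1}$ is upright, the hangers leave it to the right of $C$, and the preceding part of the chain leaves to the left. Since $h_j$ is mirrored, the following part leaves to the right. Hence the gates at $h_0$ start on the left of $C$, and the gates at $h_\ell$ start on its right.

Suppose that $C$ crosses only gates of one side. A side is a path of $M$, so the other gates form a connected spanning subgraph of the frame. This subgraph would be entirely on the left or entirely on the right of $C$, a contradiction.

So $C$ crosses gates of both sides, and the two paths follow different sides. The sides share only $u_i$ and $v_i$, so $h_{j-1}$ lies in $u_i$ and $h_j$ lies in $v_i$. The gates at $h_0$ start outside $C$ and on its left. Thus $C$ runs clockwise, and the claim follows. ◇

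**Claim 2.** *Every edge of a selected fan follows its track. In particular, the selected fans pay $\kappa_2$ for crossing gates.*

*Proof of the claim.* Direct each fan edge $e$ as its track is directed upwards, and let $L_e$ be the length of its route. If $P$ denotes the flat position of the room containing a vertex, Lemma 9(1) gives
$$\sum_e\omega_eL_e\ \ge\ \sum_e\omega_e\,\varphi_{\sigma_e}\big(P(\mathrm{head}\ e)-P(\mathrm{tail}\ e)\big).\tag{6}$$
By (5), the inner rim vertices cancel on the right. So the right side depends only on the positions of $a^j$, $b^j$ and $h_{j-1}$. If these were $a_i$, $b_i$ and $u_i$, it would equal $\sum_e\omega_e\,\mathrm{length}(e)$. The flat positions differ from these only horizontally, which changes the sum by $O(1)$.

The selected fans therefore pay at least $\kappa_2-O(W^{-2})$ for crossing gates, and only $O(W^{-2})$ of the budget remains. A crossing of a fan edge with a heavy edge costs $\Omega(W^{-1})$, so there is none. In particular, each selected fan lies inside its cycle $C$.

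The path $h_ja^{j+1}\cdots h_\ell$, which may be a single vertex, cuts the part of the room $v_i$ inside $C$ into two regions. The fan cannot cross this path. One region is incident with $a^j$ and with the gates of the tracks that end at $a_i$. The other is incident with $b^j$ and with the gates of the tracks that end at $b_i$.

We may thus give the two regions the positions $a_i$ and $b_i$, and apply (6) with $i$-positions. Now its right side is exactly $\sum_e\omega_e\,\mathrm{length}(e)$, so only $O(W^{-3})$ of the budget remains. A shortfall of $\Omega(1)$ in Lemma 9(1) would cost $\Omega(W^{-2})$. Hence the route of each fan edge $e$ is a possibly empty upward segment of slope $\sigma_e$ on the tracks of table $i$.

The first inner rim vertex now lies both on the line of the first rim edge and on the line of its hanger. These lines meet only in its intended position. By induction along the rim, all rim vertices are in their intended rooms, and the claim follows. ◇

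At most $\kappa_3+\kappa_4$ is left for the patches of the selected tiles. To each test, charge the crossings between edges of its two patches, and the crossings of these edges with gates, selected heavy edges and selected fans. No crossing is charged twice. The next claim therefore completes the proof.

**Claim 3.** *Each test is charged at least its share of $\kappa_3+\kappa_4$. Equality implies that its two patterns are equal.*

*Proof of the claim.* A curve that follows a lane crosses weight at least the toll of the lane. Indeed, in the room where the lane crosses a track, the gates of the lane and of the track alternate, and a selected edge follows the track.

Call a strand *stray* if its route is not the walk along its two lanes. By Lemma 9(3), a stray strand crosses weight $\Omega(\Phi)$ more than the tolls of these lanes, since $\Phi$ is much larger than $W$.

Next consider the dual patch, with weights measured in units of $\eta$. Let $\delta$ be the largest distance in $M$ between the rooms of two knees. By Lemma 7(2) and the max-flow min-cut theorem, the non-leg edges pay at least $5R\delta$ for crossing gates.

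Match the left legs with the right legs so that legs with a common knee are matched. By Lemma 9(3), the two pairs with a common knee have routes at least as long as their lanes. The other two pairs fall short by at most $\delta$ each. The patch therefore pays at least
$$2R\cdot(\text{total length of its lanes})+R\delta$$
for crossing gates.

If $\delta>0$, then $\delta=\Omega(\Phi)$. If $\delta=0$, then either some pair has a route that is too long by $\Omega(\Phi)$, or all four pairs follow their lanes. In the latter case the common room of the knees lies on all four routes, so it is the arena. Thus, unless every leg follows its lane, the patch pays $\Omega(\eta R\Phi)=\Omega(W^{-3})$ more than its share of $\kappa_3$. This exceeds $\kappa_4$, and the claim holds with strict inequality. So assume that every leg follows its lane.

Let $\delta_1$ be the number of stray strands, and let $\delta_2$ be the total weight of the non-leg edges that cross a gate. These cause an extra charge of $\Omega(\eta\Phi(\delta_1+\delta_2))$.

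A strand that is not stray passes through the arena once and separates its two groups of legs there. So the edges it crosses, together with those counted in $\delta_2$, contain a cut as in Lemma 7(1). The crossings between the two patches therefore cost at least
$$\eta^2(8r-\delta_1)(6R-\delta_2)\ \ge\ 48rR\,\eta^2-6R\,\eta^2(\delta_1+\delta_2).$$
Since $R\eta=O(W^{-5})$, the extra charge outweighs the possible saving.

This proves the inequality, and equality forces $\delta_1=\delta_2=0$. In that case all non-anchor vertices of both patches lie in the arena. Merging the strands where they cross each gate of the arena gives a drawing as in Lemma 8, of cost at most $48rR$ before scaling. So the two patterns are equal. ◇

The selected rows pass all tests, so they form a clique. ∎

### 5.3 Proof of Theorem 2

*Proof of Lemma 6.* Replace each rigid vertex $h$ of $G^\circ$ by an uncrossable cycle, and attach its edges to distinct vertices of the cycle in the prescribed order. The graph $G^\circ-h$ is connected, so in any drawing everything else lies on one side of this cycle. Contracting the empty side restores $h$ with an allowed order. Hence the optimum is unchanged.

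There is an integer $Z$, computable from $q$, such that multiplying all weights by $Zr$ makes them integers. The budget becomes $k=(Zr)^2\kappa$. Since $\kappa=O(W^3)$ and $r^2=O(\log N)$, we have $k\le f(q)\log N$ for a computable $f$.

Give the uncrossable edges weight $k+1$, and replace all weighted edges by parallel paths of length two. Each table has at most $N^2$ rows, so the construction takes time $f(q)N^{O(1)}$ for a suitable $f$. It is correct by Lemma 10. ∎

*Proof of Theorem 2.* Suppose Crossing Number can be solved in time $2^{k/\alpha(k)}n^{O(1)}$, with $\alpha$ computable, nondecreasing and unbounded. Run this algorithm on the instance from Lemma 6.

If $\alpha(k)\ge f(q)$, then $2^{k/\alpha(k)}\le N$. Otherwise $k$ is bounded by a computable function of $q$. In both cases Clique is solved in time $f'(q)N^{O(1)}$ for a computable $f'$. Since Clique is W[1]-complete [6], this gives FPT = W[1]. ∎

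## 6 Conclusion

Assuming FPT ≠ W[1], the optimal parameter dependence of Crossing Number is $2^{\Theta(k)}$. We mention three open problems.

First, can the factor $n^{O(1)}$ in Theorem 1 be made linear, as Grohe conjectured? The main obstacle is a linear-time replacement for the repeated use of Lemma 1.

Second, does the method extend to layered drawings? Fomin et al. [7] ask for a single-exponential algorithm on four or more layers. Our way of recovering names is not specific to unrestricted drawings, but our test by Euler's formula and our treatment of planar pieces are.

Third, our hard instances have size exponential in $k$ for each fixed $q$. Can Crossing Number be solved in time $n^{O(\sqrt k)}$?
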